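\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title[An exponential Lefschetz theorem]{An exponential Lefschetz theorem for general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(A,\Theta)$ be a general principally polarized abelian variety of large dimension $g$. We prove that every set of at most $1.05^g$ points of $A$ imposes independent conditions on $|3\Theta|$. The same holds for $|L|$ on a general polarized abelian variety of any type with $h^0(L)\geq 5^g$. We deduce that a linear space of dimension $r\leq 1.02^g$ meets a general Kummer variety in at most $\binom{r+2}{2}$ points.
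\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\Theta)$ be a principally polarized complex abelian variety of dimension $g$. By the theorem of Lefschetz, $|3\Theta|$ embeds $A$ in $\mathbb{P}^{3^g-1}$, and no smaller multiple of $\Theta$ gives an embedding. We say that a line bundle $L$ \emph{separates $N$ points} if the restriction map
\[
H^0(L)\to H^0(L|_S)
\]
is surjective for every set $S$ of at most $N$ distinct points. No general position is required of $S$. In this paper we ask how many points $3\Theta$ separates.

The question belongs to the geometric side of the Schottky problem, since Jacobians and Prym varieties carry small dependent sets. By Riemann--Roch, any $2g+2$ points of an Abel--Jacobi curve impose dependent conditions on $|3\Theta|$. So do any $4g+2$ points of the Abel--Prym curve in the Prym variety of a general double covering with at most two branch points. Conversely, Pareschi and Popa \cite{PP} characterize Jacobians by the existence of $g+2$ theta-general points which are dependent on the general translate of $|2\Theta|$. Trisecant lines and pairs of quadrisecant planes of the Kummer variety play a similar role (see \cite{Kri,GK}). The related problem of telling abelian varieties apart by the curves they contain is the motivation of Marcucci and Pirola in \cite{MP}.

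Much less is known on a general abelian variety. Bauer and Szemberg \cite{BS} proved that $(k+2)\Theta$ is $k$-jet ample. For $3\Theta$ this separates two points, and so does the criterion of \cite{Cau}. Very ampleness for general polarizations of type $(1,\dots,1,d)$ is studied in \cite{DHS}. All the results on $2\Theta$ and $3\Theta$ that we know of concern a number of points which is at most linear in $g$. We show that the true order of growth is exponential.

\begin{theorem}\label{thm:main}
Let $g$ be sufficiently large. If $(A,\Theta)$ is a general principally polarized abelian variety of dimension $g$, then $3\Theta$ separates $1.05^g$ points.
\end{theorem}

Thus, for $N\leq 1.05^g$, the variety $A\subset\mathbb{P}^{3^g-1}$ has no $(N-2)$-plane through $N$ distinct points. Since $h^0(3\Theta)=3^g$, only the base of the exponential can be improved. The statement holds on a Zariski open subset of $\mathcal{A}_g$, so there are examples over $\overline{\mathbb{Q}}$. We also have a version for polarizations of arbitrary type.

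\begin{theorem}\label{thm:types}
Let $g$ be sufficiently large and let $\delta=(\delta_1,\dots,\delta_g)$ be any type with $\delta_1\cdots\delta_g\geq 5^g$. If $(A,L)$ is general in $\mathcal{A}_g^\delta$, then $L$ separates $1.05^g$ points.
\end{theorem}

The proof has two parts. In the first we show that a small dependent set forces a positive-dimensional subvariety of small degree. We use the method of cutting down log canonical centres, due to Angehrn and Siu \cite{AS}, Kawamata \cite{Kaw} and Helmke \cite{Hel}. Our induction follows Helmke and Ghidelli--Lacini \cite{GL}, from whom we also take the idea of letting the order of vanishing depend on the local discrepancy. The closest earlier application is by Jiang \cite[Section 2]{Jia}, who runs Helmke's induction at one point of a very general abelian variety, using the integrality of cycle classes.

In the second part we rule out such a subvariety. The essential input is the recent divisibility theorem of Engel and Schreieder \cite{ES}, which builds on \cite{EGFS}. There is little room: producing the first singular divisor already costs about $e\Theta$ out of the available $3\Theta$, and the centres may have exponentially large multiplicity. However, a large multiplicity occurs only when the local discrepancy is small, and then little remains to be done. Adding up the costs gives a total of at most $2.997\,\Theta$.

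\medskip

We give two applications. The first concerns $|2\Theta|$.

\begin{cor}\label{cor:kummer}
Let $g$ be sufficiently large and let $\mathcal{K}\subset\mathbb{P}^{2^g-1}$ be the Kummer variety of a general principally polarized abelian variety of dimension $g$. A linear space of dimension $r\leq 1.02^g$ contains at most $\binom{r+2}{2}$ points of $\mathcal{K}$. In particular, every curve on $\mathcal{K}$ spans a linear space of dimension greater than $1.02^g$.
\end{cor}

The second is an exponential lower bound for the gonality of curves covering a smooth divisor in $|L|$ (Corollary \ref{cor:gon}).

Our results concern reduced sets of points only. Moreover, we do not prove that exponentially many points of a general Kummer variety are linearly independent (see Remark \ref{rmk:limits}).

\subsection{Plan of the paper}

Section \ref{sec:criterion} contains a separation criterion valid on any smooth projective variety. In Section \ref{subsec:degrees} we bound from below the degrees of subvarieties of a general abelian variety. In Section \ref{subsec:end} we check the criterion and obtain Theorems \ref{thm:main} and \ref{thm:types}. The applications are in Section \ref{sec:appl}.

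\subsection{Notation and preliminaries}\label{subsec:prelim}

\begin{enumerate}
\item The ground field is $\mathbb{C}$, and subvarieties are closed and integral. \emph{General} means outside a proper Zariski closed subset, and \emph{very general} means outside a countable union of such subsets. Logarithms are natural and $0\log 0=0$.

\item Let $X$ be a smooth projective variety of dimension $n$ with an ample line bundle $L$. A \emph{weighted ideal} is a formal product $\fd=\prod\fa_i^{c_i}$ of non-zero ideal sheaves, with $c_i\in\mathbb{Q}_{\geq0}$, together with integers $m_i\geq0$ such that $\fa_i\otimes L^{m_i}$ is globally generated. Its \emph{cost} is $t(\fd)=\sum c_im_i$. If $v$ is a divisorial valuation with log discrepancy $A_X(v)$, we set
\[
v(\fd)=\sum c_i\,v(\fa_i),\qquad a(v;\fd)=A_X(v)-v(\fd).
\]
We say that $\fd$ is \emph{lc} (respectively \emph{klt}) at $x$ if $a(v;\fd)\geq0$ (respectively $>0$) whenever the centre of $v$ contains $x$. The results recalled below are usually stated for $\mathbb{Q}$-divisors. To apply them, one replaces each $\fa_i$ by the average of sufficiently many general members of $|\fa_i\otimes L^{m_i}|$.

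\item\label{item:nadel} The multiplier ideal $\mathcal{J}(\fd)$ vanishes exactly at the points where $\fd$ is not klt. If $t(\fd)<1$, Nadel's theorem gives $H^1(X,\omega_X\otimes L\otimes\mathcal{J}(\fd))=0$ (see \cite[Section 9.4]{Laz}).

\item\label{item:conn} Let $\pi\colon Y\to X$ be a log resolution of $\fd$. The union of the prime divisors $E\subset Y$ with $a(\ord_E;\fd)\leq0$ meets every fibre of $\pi$ in a connected set (see \cite[Theorem 5.48]{KM}).

\item Let $\fd$ be lc at $x$. The \emph{lc centres} through $x$ are $X$ itself and the centres containing $x$ of the valuations with $a(v;\fd)=0$. One of them is contained in all the others (see \cite[Proposition 1.5]{Kaw}). We call it the \emph{minimal centre} at $x$.

\item\label{item:helmke} Let $\fd$ be lc at $x$ and let $\fm_x$ be the ideal of $x$. The \emph{local discrepancy} is
\[
b_x(\fd)=\max\{b\geq0:\ \fd\,\fm_x^b\text{ is lc at }x\}
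=\min_v\frac{a(v;\fd)}{v(\fm_x)},
\]
where $v$ runs over the divisorial valuations with centre $\{x\}$. The minimum is attained on any log resolution of $\fd$ and $\fm_x$, and it is zero exactly when the minimal centre is $\{x\}$. Suppose that the minimal centre $W$ has dimension $k\geq1$, and set $j=\lceil b_x(\fd)\rceil$. Helmke's theorem (\cite[Section 4]{Hel}; see also \cite{YZ} and \cite[Theorem 3.3]{GL}) states that
\[
1\leq j\leq k\qquad\text{and}\qquad \mult_xW\leq\binom{n-j}{n-k}.
\]

\item\label{item:ES} On a very general polarized abelian variety, every rational Hodge class is a multiple of a power of the polarization (see \cite[Theorem 17.4.1]{BL}). Thus a subvariety of codimension $1\leq c<g$ in a very general $(A,\Theta)\in\mathcal{A}_g$ has class $m[\Theta]^c/c!$, with $m$ a positive integer. By \cite[Theorem 1.1]{ES}, every prime $p\leq(c+1)/2$ divides $m$.
\end{enumerate}

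\section{A first separation theorem}\label{sec:criterion}

In this section $X$ is a smooth projective variety of dimension $n$ and $L$ is an ample line bundle on $X$.

\subsection{Cutting down a minimal centre}

We will produce sections that vanish to high order on a minimal centre, but not necessarily on $X$. The next two lemmas show that this is enough (cf.\ \cite[Proposition 3.2]{Hel}).

\begin{lemma}\label{lemma:valuation}
Let $\fd$ be lc at $x$, with minimal centre $W$ of positive dimension. For every integer $s\geq1$ there is a divisorial valuation $v$ with centre $\{x\}$ such that
\[
a(v;\fd)=b_x(\fd)\,v(\fm_x)\qquad\text{and}\qquad v(\cI_W)\geq s\,v(\fm_x).
\]
\end{lemma}

\begin{proof}
If $W=X$, any valuation computing $b=b_x(\fd)$ will do. Assume $W\neq X$. Take a log resolution $\pi\colon Y\to X$ of $\fd$, $\cI_W$ and $\fm_x$ which carries a divisor with centre $W$ and log discrepancy zero with respect to $\fd$. Let $E_i$ be those components of the resulting normal crossing divisor that meet $\pi^{-1}(x)$, and set
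\[
a_i=a(\ord_{E_i};\fd),\quad d_i=\ord_{E_i}(\fd),\quad
w_i=\ord_{E_i}(\cI_W),\quad \mu_i=\ord_{E_i}(\fm_x).
\]
If $a_i=0$, then $d_i>0$, and $\mu_i=0$ because $\{x\}$ is not an lc centre. Define
\[
\lambda=\min\{d_i/w_i:\ a_i=0,\ w_i>0\},
\]
and let $T$ be the set of indices attaining this minimum. For a small rational $\varepsilon>0$, the numbers
\[
a_i(\varepsilon)=a_i+\varepsilon(d_i-\lambda w_i)
\]
are non-negative, and they vanish exactly for $i\in T$. Let $b(\varepsilon)$ be the minimum of $a_i(\varepsilon)/\mu_i$ over the indices with $\mu_i>0$, and let $T'$ be the set of indices attaining it. Since $\varepsilon$ is small, $a_j=b\mu_j$ for every $j\in T'$.

The weighted ideal $\fd^{1-\varepsilon}\,\cI_W^{\varepsilon\lambda}\,\fm_x^{b(\varepsilon)}$ is lc at $x$, and its log discrepancy along $E_i$ is zero exactly for $i\in T\cup T'$. The sets $T$ and $T'$ are disjoint and non-empty. By \eqref{item:conn} of Section \ref{subsec:prelim}, there are $i\in T$ and $j\in T'$ with $E_i\cap E_j\neq\emptyset$.

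Let $v$ be the monomial valuation, at a generic point of $E_i\cap E_j$, with weight $s\mu_j$ along $E_i$ and weight $1$ along $E_j$. It is divisorial, its centre is $\{x\}$, and
\[
v(\fm_x)=\mu_j,\qquad v(\cI_W)\geq s\mu_jw_i\geq s\mu_j,\qquad
a(v;\fd)=s\mu_ja_i+a_j=b\mu_j. \qedhere
\]
\end{proof}

\begin{lemma}\label{lemma:cut}
In the situation of Lemma \ref{lemma:valuation}, let $\fa$ be an ideal sheaf with $\cI_W\subsetneq\fa\subset\cI_W+\fm_x^s$. Let $c$ be the largest number such that $\fd\,\fa^c$ is lc at $x$. Then the minimal centre of $\fd\,\fa^c$ at $x$ is strictly contained in $W$, and
\[
b_x(\fd\,\fa^c)\leq b_x(\fd)-cs.
\]
\end{lemma}

\begin{proof}
The ideal $\fa$ vanishes at $x$, so $c$ is finite. It is rational, and it is computed by a divisor $E$ on a log resolution whose centre contains $x$ and for which $\ord_E(\fa)>0$. The centre of $E$ is an lc centre of $\fd\,\fa^c$ contained in the zero set of $\fa$, which is a proper closed subset of $W$. This proves the first assertion.

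The valuation $v$ of Lemma \ref{lemma:valuation} satisfies $v(\fa)\geq s\,v(\fm_x)$. Hence $a(v;\fd\,\fa^c)\leq(b_x(\fd)-cs)\,v(\fm_x)$, which proves the second.
\end{proof}

\subsection{The numerical criterion}

In the following statement the number of points enters only as a linear factor in the lower bound for the degrees.

\begin{prop}\label{prop:criterion}
Let $N\geq1$ be a real number and let $0<\sigma_1\leq\dots\leq\sigma_n$ be rational numbers with
\begin{equation}\label{eq:sum}
\sum_{j=1}^n\frac1{\sigma_j}<1.
\end{equation}
Assume that every subvariety $W\subset X$ of dimension $k\geq1$ satisfies
\begin{equation}\label{eq:degree}
L^k\cdot W>N\binom{n-j}{n-k}\sigma_j^k\qquad\text{for } j=1,\dots,k.
\end{equation}
Then $\omega_X\otimes L$ separates $N$ points.
\end{prop}

\begin{proof}
Let $S$ be a non-empty set of at most $N$ points. By induction on its cardinality, it suffices to find a section of $\omega_X\otimes L$ which vanishes at all points of $S$ except exactly one. For $0\leq b\leq n$ set
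\[
R(b)=\int_0^b\frac{ds}{\sigma_{\lceil s\rceil}}.
\]
Consider triples $(\fd,W,S')$, where $\fd$ is a weighted ideal, $W$ is a subvariety and $\emptyset\neq S'\subset S$. We call such a triple \emph{admissible} if:
\begin{enumerate}
\item[(a)] at every point of $S'$, $\fd$ is lc with minimal centre $W$;
\item[(b)] at every point of $S\setminus S'$, $\fd$ is not lc;
\item[(c)] $t(\fd)+R(b_x(\fd))<1$ for every $x\in S'$.
\end{enumerate}
The trivial weighted ideal has cost $0$ and local discrepancy $n$. By \eqref{eq:sum}, the triple $(\cO_X,X,S)$ is admissible. Given an admissible triple with $k=\dim W\geq1$, we construct in Steps I--III another one whose centre has smaller dimension.

\smallskip
\emph{Step I: a section on $W$.}

\noindent For $x\in S'$ set $j(x)=\lceil b_x(\fd)\rceil$. Helmke's theorem and \eqref{eq:degree} give
\[
\sum_{x\in S'}\mult_xW\cdot\sigma_{j(x)}^k<L^k\cdot W.
\]
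Let $m$ be large and divisible, and put $s_x=m\sigma_{j(x)}$. Comparing the leading terms of the Hilbert polynomial of $W$ and of its Hilbert--Samuel polynomials, we find a non-zero section of $L^m|_W$ lying in $\fm_x^{s_x}\cO_W$ for every $x\in S'$. We may assume that it lifts to a section $f$ on $X$ and that $\cI_W\otimes L^m$ is globally generated. Let $\fa$ be the ideal generated by $\cI_W$ and $f$. Then $\fa\otimes L^m$ is globally generated and
\[
\cI_W\subsetneq\fa\subset\cI_W+\fm_x^{s_x}\qquad\text{for every }x\in S'.
\]

\smallskip
\emph{Step II: the cost of the cut.}

\noindent Let $c$ be the largest number such that $\fd_1=\fd\,\fa^c$ is lc at some point of $S'$. Let $S_1\subset S'$ be the set of points where it is lc. Then $t(\fd_1)=t(\fd)+cm$, and $\fd_1$ is not lc at any point of $S\setminus S_1$.

Let $x\in S_1$. By Lemma \ref{lemma:cut}, the minimal centre $W_x$ of $\fd_1$ at $x$ is strictly contained in $W$, and $b_x(\fd_1)\leq b_x(\fd)-cm\sigma_{j(x)}$. As the $\sigma_j$ are non-decreasing,
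\[
R(b_x(\fd))-R(b_x(\fd_1))\geq\frac{b_x(\fd)-b_x(\fd_1)}{\sigma_{j(x)}}\geq cm.
\]
Hence $\fd_1$ satisfies (c) at the points of $S_1$.

\smallskip
\emph{Step III: reduction to a single centre.}

\noindent Let $W'$ be maximal, with respect to inclusion, among the $W_x$ with $x\in S_1$. Set $S_2=\{x\in S_1:W_x=W'\}$. If $y\in S_1\setminus S_2$, then $W_y$ contains no point of $S_2$. Otherwise $W'\subset W_y$ by minimality of the centre at that point, and then $W'=W_y$.

We can therefore choose an effective divisor $D$ in a multiple of $|L|$ which contains all these $W_y$ and misses $S_2$. Let $\fd_2=\fd_1\,\cI_D^{\varepsilon}$, with $\varepsilon>0$ rational. It agrees with $\fd_1$ near $S_2$ and it is not lc at any point of $S\setminus S_2$. Since the inequality in (c) is strict, $(\fd_2,W',S_2)$ is admissible for small $\varepsilon$.

\smallskip
\emph{Step IV: conclusion.}

\noindent After at most $n$ repetitions we reach an admissible triple $(\fd,\{x\},\{x\})$. Let $v$ have centre $\{x\}$ and $a(v;\fd)=0$. Set
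\[
\lambda=v(\fd)/v(\fm_x),\qquad \fd'=\fd^{1-\varepsilon}\,\fm_x^{\varepsilon\lambda}.
\]
For small rational $\varepsilon>0$ we have $t(\fd')<1$, and $\fd'$ is not lc at the points of $S\setminus\{x\}$. It is not klt at $x$, since $a(v;\fd')=0$. It is klt on a punctured neighbourhood of $x$, since $\fd$ is lc near $x$.

So the scheme $Z$ defined by $\mathcal{J}(\fd')$ contains $S$ and has $x$ as an isolated point. By Nadel's theorem, every section of $(\omega_X\otimes L)|_Z$ extends to $X$. We extend a section which is a generator at $x$ and is zero on the rest of $Z$.
\end{proof}

\section{The exponential Lefschetz theorem}

\subsection{Degrees of subvarieties}\label{subsec:degrees}

Let $(A,L)$ be a polarized abelian variety of dimension $g$. We normalize the degree of a subvariety $W$ of dimension $k$ by
\[
d_L(W)=\frac{(g-k)!}{g!}\,L^k\cdot W.
\]
For a principal polarization, a subvariety of class $m[\Theta]^{g-k}/(g-k)!$ has $d_\Theta(W)=m$.

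\begin{lemma}\label{lemma:degrees}
There is an integer $g_0$ with the following property. Let $g\geq g_0$, let $\delta$ be any type and let $(A,L)\in\mathcal{A}_g^\delta$ be general. Then every subvariety $W\subset A$ of dimension $k\geq1$ satisfies
\begin{align}
\log d_L(W)&\geq\frac{g-k}{2}-\frac{g}{1000},\label{eq:d1}\\
\log d_L(W)&\geq\frac kg\log(\delta_1\cdots\delta_g).\label{eq:d2}
\end{align}
\end{lemma}

\begin{proof}
A subvariety violating one of the inequalities has bounded degree. Over a finite level cover of $\mathcal{A}_g^\delta$, such subvarieties are parametrized by finitely many components of the relative Chow scheme. The locus where one exists is therefore constructible, and it is enough to treat a very general $(A,L)$. The case $k=g$ is clear, so let $c=g-k\geq1$.

Choose an isogeny $\rho\colon A\to A_0$ and a principal polarization $\Theta$ on $A_0$ with $L\equiv\rho^*\Theta$. Then $(A_0,\Theta)$ is very general, and $d_L(W)\geq d_\Theta(\rho(W))$ by the projection formula. The theorem of Engel and Schreieder gives
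\[
\log d_L(W)\geq\sum_{p\leq(c+1)/2}\log p.
\]
By the prime number theorem, if $g$ is large then $\sum_{p\leq y}\log p\geq y-g/1000$ for all $0\leq y\leq g/2$. This proves \eqref{eq:d1}, with $g_0$ independent of $\delta$.

Write $c_1(L)$ in a symplectic basis, with $\delta_1\mid\delta_2\mid\dots\mid\delta_g$. One sees that $c_1(L)^c/(c!\,\delta_1\cdots\delta_c)$ is a primitive element of the lattice $H^{2c}(A,\mathbb{Z})$. By \eqref{item:ES} of Section \ref{subsec:prelim}, the class of $W$ is a positive integral multiple of it. Hence, as in \cite{Jia},
\[
d_L(W)\geq\delta_{c+1}\cdots\delta_g\geq(\delta_1\cdots\delta_g)^{k/g}. \qedhere
\]
\end{proof}

\subsection{End of proof of Theorems \ref{thm:main} and \ref{thm:types}}\label{subsec:end}

We need an elementary inequality. Set $\psi(\beta)=-(1-\beta)\log(1-\beta)$.

\begin{lemma}\label{lemma:calculus}
Let $\gamma\in\mathbb{R}$ and $\beta_0\geq0$ satisfy $e^{\gamma-1}\leq1-\beta_0$. If $\beta\geq\beta_0$ and $0\leq u\leq1-\beta$, then
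\[
u\log u-\gamma(u+\beta)+\psi(\beta)\geq-e^{\gamma-1}-\gamma\beta_0+\psi(\beta_0).
\]
\end{lemma}

\begin{proof}
The function $\varphi(u)=u\log u-\gamma u$ decreases up to $u_0=e^{\gamma-1}$ and increases afterwards, and $\varphi(u_0)=-u_0$. After adding $\gamma$ to both sides, the claim reads
\[
\varphi(u)-\varphi(1-\beta)\geq\varphi(u_0)-\varphi(1-\beta_0).
\]
If $1-\beta\geq u_0$, then $\varphi(u)\geq\varphi(u_0)$ and $\varphi(1-\beta)\leq\varphi(1-\beta_0)$. If $1-\beta\leq u_0$, the left side is non-negative and the right side is non-positive.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:types}]
Let $g\geq g_0$. For Theorem \ref{thm:main} put $L=\cO_A(3\Theta)$ and $\ell=3$. For Theorem \ref{thm:types} put $\ell=5$. Since $\omega_A$ is trivial, it suffices to check the hypotheses of Proposition \ref{prop:criterion} with $n=g$ and $N=1.05^g$.

\smallskip
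\emph{Step I: choice of the $\sigma_j$.}

\noindent Divide $[0,1]$ into the intervals $[0,0.1)$, $[0.1,0.2)$, $[0.2,0.3)$, $[0.3,0.4)$ and $[0.4,1]$. To the interval with left endpoint $\beta_0$ we attach the constants $c,a,a'$ of the table below. We also set
\[
\gamma=1+a'-\log c,\qquad G=a-e^{\gamma-1}-\gamma\beta_0+\psi(\beta_0).
\]
The last two columns are truncated decimal expansions.
\[
\begin{array}{c|c|ccc|cc}
\ell&\beta_0&c&a&a'&e^{\gamma-1}&G\\ \hline
3&0&3.67&0.5&0.5&0.4492&0.0507\\
 &0.1&3.23&0.5&0.5&0.5104&0.0516\\
 &0.2&3.01&0.5&0.5&0.5477&0.0511\\
 &0.3&2.90&0.5&0.5&0.5685&0.0505\\
 &0.4&2.86&0.5&0.5&0.5764&0.0503\\ \hline
5&0&14.5&0.3&0.3+0.6\log5&0.2445&0.0554\\
 &0.1&7.2&0&0&0.1388&0.0533\\
 &0.2&4.5&0&0&0.2222&0.0571\\
 &0.3&3.6&0&0&0.2777&0.0561\\
 &0.4&3.2&0&0&0.3125&0.0592
\end{array}
\]
In every row $e^{\gamma-1}\leq1-\beta_0$ and $G>0.05$.

Regard $c$ as a non-increasing step function on $[0,1]$. Its integral is $2.997$ if $\ell=3$ and $4.9$ if $\ell=5$. The rational numbers
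\[
\sigma_j=\frac{\ell g}{c(j/g)},\qquad j=1,\dots,g,
\]
are non-decreasing, and
\[
\sum_{j=1}^g\frac1{\sigma_j}\leq\frac1\ell\int_0^1c(\beta)\,d\beta<1.
\]
This is \eqref{eq:sum}.

\smallskip
\emph{Step II: the degree inequalities.}

\noindent Let $W$ be a subvariety of dimension $k\geq1$ and let $1\leq j\leq k$. Set
\[
\beta=j/g,\qquad\kappa=k/g,\qquad u=\kappa-\beta,
\]
and take the constants of the interval containing $\beta$. We claim that
\begin{equation}\label{eq:linear}
\frac1g\log d_L(W)\geq\kappa\log\ell+a-a'\kappa-0.001.
\end{equation}
For $\ell=3$ this is \eqref{eq:d1} applied to $\Theta$, since $d_L(W)=3^kd_\Theta(W)$. For $\ell=5$ and $\beta_0>0$ it follows from \eqref{eq:d2}. For $\ell=5$ and $\beta_0=0$, add $0.6$ times \eqref{eq:d1} to $0.4$ times \eqref{eq:d2}.

We have to bound from below the quotient
\[
Q=\frac{L^k\cdot W}{\binom{g-j}{g-k}\sigma_j^k}
=d_L(W)\,\frac{g!}{(g-j)!}\,(k-j)!\,\Bigl(\frac{c}{\ell g}\Bigr)^k.
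\]
Comparing sums with integrals, we get
\begin{align*}
\log\frac{g!}{(g-j)!}&\geq j\log g-j+g\,\psi(\beta),\\
\log(k-j)!&\geq(k-j)\log g-(k-j)+g\,u\log u.
\end{align*}
The terms in $\log g$ cancel in $\log Q$. By \eqref{eq:linear} and Lemma \ref{lemma:calculus},
\[
\frac1g\log Q\geq a-\gamma\kappa+u\log u+\psi(\beta)-0.001\geq G-0.001>0.049.
\]
Since $\log1.05<0.049$, we have $Q>N$. This is \eqref{eq:degree}.
\end{proof}

\begin{rmk}
Generality and the size of $g$ were used only in Lemma \ref{lemma:degrees}. So the following holds for \emph{every} principally polarized abelian variety. If some set of at most $1.05^g$ points is dependent on $|3\Theta|$, then there is a subvariety $W$, of some dimension $k\geq1$, with $d_\Theta(W)<e^{(g-k)/2-g/1000}$.
\end{rmk}

\begin{rmk}\label{rmk:limits}
Condition \eqref{eq:sum} forces $\sigma_g>g$, so \eqref{eq:degree} for $W=A$ requires $L^g>Ng^g$. For $3\Theta$ the method therefore cannot give a base larger than $3/e=1.103\ldots$. For $2\Theta$ it gives nothing in large dimension.
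\end{rmk}

\section{Applications}\label{sec:appl}

\subsection{Linear sections of the Kummer variety}

\begin{proof}[Proof of Corollary \ref{cor:kummer}]
Take $\Theta$ symmetric. Suppose that a linear space $\Lambda$ of dimension $r\leq1.02^g$ contains $M=\binom{r+2}{2}+1$ distinct points of $\mathcal{K}$. Let $S\subset A$ be their inverse image. It is symmetric, and for large $g$ it has at most $2M\leq1.05^g$ elements.

Choose a translate $\Theta'$ of $\Theta$ which misses $S$. Since $\cO_A(4\Theta-\Theta')$ is a translate of $\cO_A(3\Theta)$, Theorem \ref{thm:main} shows that $S$ imposes independent conditions on $|4\Theta|$. For $p\in S$, let $s$ be a section of $\cO_A(4\Theta)$ vanishing on $S\setminus\{p\}$ but not at $p$. Then $s(z)+s(-z)$ is an even section vanishing on $S\setminus\{\pm p\}$ but not at $p$. This remains true when $2p=0$, because $-1$ then acts trivially on the fibre of $\cO_A(4\Theta)$ at $p$.

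The even sections of $\cO_A(4\Theta)$ are spanned by the functions $\theta[\epsilon,\eta](2z)$ with even characteristic. In terms of the second order theta functions $\Theta_\nu$, the addition formula (see \cite[Chapter IV]{Igu}) gives
\[
\theta[\epsilon,\eta](0)\,\theta[\epsilon,\eta](2z)
=\sum_{\nu\in(\mathbb{Z}/2)^g}\pm\,\Theta_\nu(z)\,\Theta_{\nu+\epsilon}(z).
\]
No even theta constant vanishes on a general $A$, so every even section is a quadratic form in the $\Theta_\nu$. Hence the $M$ points impose independent conditions on the quadratic forms on $\Lambda$. These form a vector space of dimension $M-1$, a contradiction.
\end{proof}

\subsection{Curves covering a hypersurface}

The passage from separation of points to gonality is the one used in \cite{BDELU}.

\begin{cor}\label{cor:gon}
Let $(A,L)$ be as in Theorem \ref{thm:types}, or let $L=\cO_A(3\Theta)$ with $(A,\Theta)$ as in Theorem \ref{thm:main}. Let $X\in|L|$ be any smooth divisor. Then the general member of any family of irreducible curves covering $X$ has gonality greater than $1.05^g$.
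\end{cor}

\begin{proof}
Let $f\colon C\to X$ be the normalization of a general member. Its normal sheaf is generically generated by global sections, so there is a non-zero map $f^*L=f^*\omega_X\to\omega_C$. Suppose that $C\to\mathbb{P}^1$ has degree $d\leq1.05^g$. A general fibre $F$ consists of $d$ points with distinct images in $A$, and the map $f^*L\to\omega_C$ vanishes at none of them. Hence $F$ imposes independent conditions on $H^0(C,\omega_C)$. By Riemann--Roch, $h^0(\cO_C(F))=1$, which is absurd.
\end{proof}

\end{document}
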